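\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\qedsymbol}{Q.E.D.}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\title[Moments of zeta functions of curves on a surface]{Sharp bounds for moments of zeta functions of curves on a surface over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix any finite field and any real $k\ge 0$. We find the order of magnitude of the $2k$-th moment, along the critical line, of the zeta functions of smooth plane curves of large degree. At each individual point of the line we prove the upper bound predicted by random matrix theory, which at the central point is $O(g^{k(2k+1)})$ for curves of genus $g$. The results hold for hypersurface sections of any smooth projective surface.

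Interpolation shows that about $\sqrt g$ points lie on a random such curve independently of one another, and independence then fails. We show that, once curves with a component of small degree are removed, it persists on average for a constant multiple of $g$ points.
\end{abstract}

\maketitle

\section{Introduction}
Fix a smooth, geometrically connected, projective surface $Y\subset\PP^N$ over a finite field $\F_q$. For a form $f$ over $\F_q$ put $X_f=Y\cap\{f=0\}$, and let $\cF_d$ be the set of $f$ of degree $d$ for which $X_f$ is a smooth curve. For $f\in\cF_d$ write
$$L_f(z)=\prod_{j=1}^{2g}(1-\omega_jz),$$
where the $q^{1/2}\omega_j$ are the Frobenius eigenvalues on the quotient $H^1(X_f)/H^1(Y)$ of geometric $\ell$-adic cohomology groups. Then $g\asymp d^2$, and $|\omega_j|=1$ by Weil's theorem.

\begin{thm}
Let $k\ge0$ be fixed. For all large $d$, uniformly in real $\theta$,
$$\frac1{|\cF_d|}\sum_{f\in\cF_d}|L_f(e^{i\theta})|^{2k}\ll g^{k^2}\min\Big\{g,\frac1{|\sin\theta|}\Big\}^{k^2+k}.$$
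\end{thm}

Throughout, implicit constants may depend on $k$, on $q$ and on $Y\subset\PP^N$. After integrating over $\theta$ we can match this bound from below.

\begin{thm}
Let $k\ge0$ be fixed, and put $k_0=(\sqrt5-1)/2$. For all large $d$,
$$\frac1{|\cF_d|}\sum_{f\in\cF_d}\int_0^{2\pi}|L_f(e^{i\theta})|^{2k}\,d\theta\asymp
\begin{cases}g^{k^2}&\text{if }k<k_0,\\ g^{k^2}\log g&\text{if }k=k_0,\\ g^{2k^2+k-1}&\text{if }k>k_0.\end{cases}$$
\end{thm}

The main example is $Y=\PP^2$. Then $X_f$ runs over the smooth plane curves of degree $d$, their genus is $g=(d-1)(d-2)/2$, and
$$\zeta_{X_f}(s)=\frac{L_f(q^{1/2-s})}{(1-q^{-s})(1-q^{1-s})}.$$
Katz and Sarnak \cite{KaS} model this family by the compact symplectic group, and the model becomes exact as $q\to\infty$ with $d$ fixed. For fixed $q$, the conjectures of Keating and Snaith \cite{KeS} predict that the $2k$-th moment at $s=1/2$ has order $g^{k(2k+1)}$. Theorem 1 gives the upper bound in that prediction. The change of behaviour at $k_0$ also occurs for symplectic matrices: see Claeys, Forkel and Keating \cite{CFK}.

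Over a fixed field, much is known about moments for cyclic covers of the line. For hyperelliptic curves Florea \cite{Fl} obtained upper bounds within a factor $g^\epsilon$ of the conjecture, using a method of Soundararajan \cite{So}. Harper \cite{Ha} refined that method to give sharp bounds for the Riemann zeta function on the Riemann Hypothesis, and David, Florea and Lal\'in \cite{DFL} applied the refinement to cubic covers. When $q$ is large in terms of the moment, asymptotics in the hyperelliptic family follow from \cite{BDPW} and \cite{MPPR}.

For plane curves, and for sections of other surfaces, the results concern points of small degree. Poonen \cite{Po} found the density of the smooth sections. Bucur, David, Feigon and Lal\'in \cite{BDFL}, and Bucur and Kedlaya \cite{BK}, found the distribution of the number of rational points, and Howe \cite{Ho} described the limiting joint law of any fixed set of coefficients of $L_f$. We know of no published bound for the moments in Theorem 1 that is polynomial in $g$. The pointwise bound is $\exp(O(g/\log g))$.

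\vspace{12pt}
Here is the difficulty. The Euler product of $\zeta_{X_f}$ runs over the closed points $x$ of $Y$ with $f(x)=0$, and one would like to treat these events as independent, with probabilities $q^{-\deg x}$. Cutting the product off at degree $R$ costs a factor $e^{O(g/R)}$. To use the methods of Soundararajan and Harper we therefore need independence for sets of points whose total degree is of order $d^2$.

Interpolation supplies it up to total degree $d+1$, and in the plane $d+2$ collinear points are already dependent. The effect is large. A plane curve contains a given rational line with probability $q^{-d-1}$, and it then gains about $q^r$ points over $\F_{q^r}$. Since we must resolve fluctuations of size $q^{r/2}$, these curves dominate the average as soon as $r$ is a little larger than $2d$.

We discard the curves having a component of small degree, and use this restriction in two ways. First we express it by a short inclusion--exclusion sum. A set of points of total degree $n$ can then have a non-negligible correlation only if, away from a curve of small degree, it has the Cayley--Bacharach property. A linear version of Kneser's addition theorem shows that such a set lies on a curve of degree $O(n/d)$. For these remaining sets we undo the inclusion--exclusion and appeal to B\'ezout's theorem: our curve meets any one curve of degree $O(n/d)$ in only $o(n)$ closed points. There are $q^{O(n^2/d^2)}$ curves of that degree, which is far fewer than $q^{n/2}$ when $n$ is a small multiple of $d^2$. The result is Lemma 1, the main new estimate of the paper. Given the mean value theorem that follows from it, we obtain Theorem 1 by Harper's splitting argument \cite{Ha}.

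Theorem 2 is proved in \S5, which also treats moments at several points and moments of Tate--Shafarevich groups. In \S6 we describe what the argument leaves open.

\section{Some tools}
For $f\in\cF_d$ let $\tau_r=-\sum_j\omega_j^r$, a real number. Our first tool is a function field form of Soundararajan's inequality \cite{So}.

\begin{prop}
For $f\in\cF_d$, real $\theta$ and any integer $R\ge1$,
$$\log|L_f(e^{i\theta})|\le\sum_{r\le R}\Big(1-\frac rR\Big)e^{-2r/R}\,\frac{\tau_r\cos r\theta}{r}+\frac{3g}R .$$
\end{prop}

\begin{proof}
Let $|\omega|=1$, $\rho=e^{-2/R}$ and $u=\rho\omega$. Comparing power series,
$$\log(1-u)=-\sum_{r\le R}\Big(1-\frac rR\Big)\frac{u^r}r-\frac1R\,\frac u{1-u}+\frac1R\int_0^u\frac{v^R\,dv}{(1-v)^2}.$$
Put $\Pi=(1-\rho^2)/|1-u|^2$, so that $\Re(u/(1-u))=(\Pi-1)/2$. On the segment of integration $|1-v|\ge|1-u|/2$, and also $\rho/(1-\rho^2)\le R/4$. So the integral has modulus at most $e^{-2}\Pi$, and the last two terms have total real part at most $1/(2R)$. Finally $|1-u|^2\ge\rho|1-\omega|^2$ gives $\log|1-\omega|\le\log|1-u|+1/R$. Now sum over $\omega=\omega_je^{i\theta}$.
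\end{proof}

The second tool is a case of the linear Kneser theorem of Mirandola and Z\'emor \cite{MZ}. Its proof goes back to Hou, Leung and Xiang \cite{HLX}, and is short enough to recall. Let $Z$ be a finite set, and consider the algebra of functions $Z\to\Fb$. Each subalgebra containing $1$ consists of the functions constant on the blocks of some partition of $Z$. For subspaces $A,B$ we write $AB$ for the span of their products. The \emph{stabiliser} of $A$ is the subalgebra $\{c:cA\subset A\}$.

\begin{prop}
If $A$ and $B$ contain $1$, and the stabiliser of $AB$ consists of the constants, then $\dim AB\ge\dim A+\dim B-1$.
\end{prop}

\begin{proof}
We first show, with no hypothesis on the stabiliser, that there are a subalgebra $H$ and an $H$-module $M$ with
$$A\subset M\subset AB,\qquad \dim M+\dim H\ge\dim A+\dim B.$$
The units in $A$ span $A$. If $aB\subset A$ for every such unit $a$, take $M=A$ and let $H$ be generated by $B$. Otherwise choose a unit $a\in A$ with $aB\not\subset A$, and replace $(A,B)$ by $(A+aB,\,B\cap a^{-1}A)$. This preserves the sum of the dimensions, does not enlarge the product, and lowers $\dim B$. So the claim follows by induction.

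Apply it to $(A,b^{-1}B)$ for each unit $b\in B$. We get an $H_b$-module $M_b$ with $bA\subset M_b\subset AB$, satisfying the same inequality. There are finitely many subalgebras, and $B$ is not a finite union of proper subspaces. Hence, for some $H$, the $b$ with $H_b=H$ span $B$. Then $AB$ is the sum of the corresponding $M_b$, so $H$ stabilises $AB$ and $\dim H=1$.
\end{proof}

We also need some standard facts about $Y$. The letter $x$ always denotes a closed point of $Y$, and $p_x=q^{-\deg x}$. For a finite set $D$ of closed points, $\deg D$ is the sum of their degrees.

\emph{Points.} Let $A_s=O(q^{s/2})$ be the trace of the $s$-th power of Frobenius on $H^1(Y)$. By Deligne's theorem \cite{De} and duality, $\#Y(\F_{q^s})=q^{2s}-q^sA_s+O(q^s)$. Thus
\begin{equation}\label{points}
s\sum_{\deg x=s}p_x=q^s-A_s+O(1).
\end{equation}
There are $O(q^{2n})$ sets $D$ of degree $n$, because the pole of the zeta function of $Y$ nearest the origin is a simple one at $q^{-2}$. Separating the points of degree at most $\frac14\log_q\deg D$ shows that
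\begin{equation}\label{few}
|D|\ll\frac{\deg D}{\log(2+\deg D)} .
\end{equation}

\emph{Curves.} A \emph{section of degree $t$} is the zero set in $Y$ of a form of degree $t$ that does not vanish identically on $Y$. A \emph{curve} $\Gamma\subset Y$ means a reduced closed subscheme of pure dimension one. Both are over $\F_q$ unless we say otherwise. There is a constant $C\ge1$ for which the following hold, for all $t,j\ge1$.
\begin{enumerate}
\item[(a)] The restrictions to $Y$ of forms of degree $t$ make up a space of dimension at least $\binom{t+2}2$ and at most $Ct^2$.
\item[(b)] Every curve of degree $j$ lies in a section of degree $j$, and there are at most $q^{Cj^2}$ such curves.
\item[(c)] Vanishing on a curve of degree $j\le d$ imposes at least $jd/2$ linear conditions on forms of degree $d$.
\item[(d)] A curve of degree $j$ has $O(jq^s)$ points over $\F_{q^s}$.
\end{enumerate}
Indeed, take a finite linear projection $Y\to\PP^2$ over $\Fb$. Pulling back forms gives the lower bound in (a), and the Hilbert polynomial gives the upper bound. Pulling back an equation for the image of $\Gamma$ gives a section containing $\Gamma$. It can be chosen over $\F_q$, since the ideals of $\Gamma$ and $Y$ are defined over $\F_q$. A section of degree $j$ contains at most $2^{j\deg Y}$ curves, so (b) follows. A general hyperplane meets $\Gamma$ in $j$ distinct points, so the Hilbert function of $\Gamma$ increases by at least $\min\{i+1,j\}$ in degree $i$. This gives (c). For (d), apply \cite[Lemma 2.1]{CM} on each standard affine chart.

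\emph{Singularities.} From now on $f$ is a uniformly random form of degree $d$, and $\cS$ is the event $f\in\cF_d$. The \emph{jet} of $f$ at $x$ is its image in $\mathcal O_{Y,x}/\mathfrak m_x^2$, after dividing by the $d$-th power of a fixed coordinate not vanishing at $x$. So $\cS$ holds exactly when no jet is zero. We use three results of Poonen \cite[Theorem 1.1 and \S2]{Po}, whose error terms are made explicit in \cite{BK}. For large $d$:
\begin{enumerate}
\item[(e)] $\Pr(\cS)\gg1$.
\item[(f)] The jets at a set of points of total degree at most $\sqrt d$ are independent and uniform.
\item[(g)] The probability of a zero jet at some point of degree greater than $\sqrt d$ is $O(q^{-\sqrt d})$.
\end{enumerate}

\section{Outline of the proof of Theorem 1}
We take $k>0$ and $d$ large. Put
$$\xi_x=\one_{f(x)=0}-p_x,\qquad \xi_D=\prod_{x\in D}\xi_x .$$
We write $\E$ for expectation over $f$, and $\E^*$ for expectation in the model in which all the jets are independent and uniform. Let $\epsilon=1/(8C)$, and let $\cI$ be the event that $f$ vanishes on no curve of degree at most $\epsilon d$. A smooth $X_f$ is connected, hence irreducible, and has degree at least $d$. Thus $\cS\subset\cI$.

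In the next two lemmas, $\Sigma$ is any set of closed points with $\deg\Sigma\le\sqrt d$. A \emph{local weight} is a function of the jets at $\Sigma$ of modulus at most $1$. For Theorem 1 we only need $\Sigma$ to be empty.

\begin{lem}
There is a constant $0<\kappa<1$, depending only on $Y\subset\PP^N$, such that for $1\le n\le\kappa d^2$ and any local weights $\eta_D$,
$$\sum_{\substack{\deg D=n\\ D\cap\Sigma=\emptyset}}\big|\E[\one_{\cI}\,\eta_D\,\xi_D]\big|\ll q^{n/3-d/200}.$$
\end{lem}

For a polynomial $Q=\sum c_{m_1,\dots,m_J}u_1^{m_1}\cdots u_J^{m_J}$, define
$$\|Q\|=\sum|c_{m_1,\dots,m_J}|\,m_1!\cdots m_J!.$$

\begin{lem}
Let $P_i=\sum_{\deg x\le R_i}a_{i,x}\xi_x$ for $1\le i\le J$, where $\sum_i|a_{i,x}|\le Kp_x^{1/2}$ for every $x$. If $\sum_iR_i\deg_{u_i}Q\le\kappa d^2$, then for any local weight $\eta$,
$$\E[\one_{\cI}\,\eta\,Q(P_1,\dots,P_J)]=\E^*[\eta\,Q(P_1,\dots,P_J)]+O_K(\|Q\|q^{-d/300}).$$
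\end{lem}

The third lemma rewrites the sum in Proposition 1 in terms of the $\xi_x$. Set
$$\Lambda_R=\log\min\{R,1/|\sin\theta|\}.$$

\begin{lem}
Let $R\ge1$ be an integer, and let $\max\{0,1-3r/R\}\le v(r)\le1$ for $1\le r\le R$. Define
$$P=\sum_{\deg x\le R}a_x\xi_x,\qquad a_x=\sum_{j\le R/\deg x}\frac{v(j\deg x)\cos(j\theta\deg x)}{j}\,p_x^{j/2}.$$
Then $|a_x|\le4p_x^{1/2}$ and $\E^*e^{2kP}\asymp R^{k^2}e^{k^2\Lambda_R}$. On $\cS$ we have
$$\sum_{r\le R}v(r)\frac{\tau_r\cos r\theta}r=P+\frac{\Lambda_R}2+O(1).$$
\end{lem}

\begin{lem}
For each fixed $k>0$ we have $\E[\one_{\cS}|L_f(e^{i\theta})|^{2k}]\le d^{O(1)}$, uniformly in $\theta$.
\end{lem}

We now deduce Theorem 1. Write $P^{(R)}$ for the sum $P$ of Lemma 3 with $v(r)=(1-r/R)e^{-2r/R}$. By Proposition 1, on $\cS$ we have
\begin{equation}\label{upper}
\log|L_f(e^{i\theta})|\le P^{(R)}+\frac{\Lambda_R}2+O\Big(\frac{d^2}R\Big)\qquad(1\le R\le d^2).
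\end{equation}
For finitely many real numbers $b_x$ with $|b_x|\le K$, independence gives
\begin{equation}\label{mgf}
1\le\E^*\exp\Big(\sum_xb_x\xi_x\Big)\le\exp\Big(O_K\Big(\sum_xb_x^2p_x\Big)\Big),
\end{equation}
and $\sum_{\deg x=s}p_x^2\ll1/s$ by \eqref{points}. Suppose that $P=\sum_{\deg x\le R}b_x\xi_x$ with $|b_x|\le Kp_x^{1/2}$. Since $u^m\le m!(e^u+e^{-u})$, Lemma 2 and \eqref{mgf} show that
\begin{equation}\label{moment}
\E[\one_{\cI}P^m]\ll_K m!\,d^{O_K(1)}\qquad(m\text{ even},\ mR\le\kappa d^2).
\end{equation}

Let $B$ be a large constant, depending on $k$ and $Y$. Choose a power of two $R_1$ with $\log^2d\le d^2/R_1<2\log^2d$. Put $R_0=0$, and for $i\ge1$ put
$$R_i=2^{i-1}R_1,\qquad V_i=d^2/R_i,\qquad \ell_i=2\lceil5V_i^{3/4}\rceil .$$
Let $J$ be the largest index with $V_J\ge B$. For $B$ large enough,
\begin{equation}\label{budget}
\sum_{i\le J}\ell_iR_i\le12d^2\sum_{i\le J}V_i^{-1/4}\le\frac{\kappa d^2}2 .
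\end{equation}
For $1\le i\le j\le J$, let $P_{i,j}$ be the part of $2kP^{(R_j)}$ with $R_{i-1}<\deg x\le R_i$. By \eqref{mgf}, for any fixed $u$ we have $\E^*e^{u|P_{1,j}|}\le d^{O(1)}$. When $i\ge2$ the coefficients of $P_{i,j}$ are $O(q^{-R_1/2})$, and so
\begin{equation}\label{gauss}
\E^*e^{u|P_{i,j}|}\le2e^{O(u^2)}\qquad(i\ge2,\ 0\le u\le d).
\end{equation}

Let $T_\ell(u)=\sum_{a\le\ell}u^a/a!$. For even $\ell$ this is positive on the real line. Estimating the tail of the series gives
\begin{equation}\label{taylor}
T_\ell(u)=e^u(1+O(e^{-\ell}))\ \text{ if }|u|\le\ell/10,\qquad |T_\ell(u)-e^u|\le2^{-\ell}e^{2|u|}\ \text{ for all }u.
\end{equation}
The second estimate shows that $\E^*T_{\ell_i}(P_{i,j})=(1+O(2^{-\ell_i/2}))\E^*e^{P_{i,j}}$. Put
$$W_j=\prod_{i\le j}T_{\ell_i}(P_{i,j}),\qquad \mathcal M=g^{k^2}e^{(k^2+k)\Lambda_g},$$
so that $\mathcal M$ is the bound claimed in Theorem 1. By independence and Lemma 3,
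\begin{equation}\label{W}
e^{k\Lambda_{R_j}}\,\E^*W_j\asymp R_j^{k^2}e^{(k^2+k)\Lambda_{R_j}}\ll\mathcal M .
\end{equation}

Call the index $i$ \emph{bad} if $|P_{i,l}|>V_i^{3/4}$ for some $l$ with $i\le l\le J$. For $0\le j<J$ let $\cS_j$ be the part of $\cS$ on which the first bad index is $j+1$, and let $\cS_J$ be the part with no bad index. For $j\ge1$, \eqref{upper} and \eqref{taylor} give
\begin{equation}\label{pointwise}
|L_f(e^{i\theta})|^{2k}\le e^{O(V_j)}e^{k\Lambda_{R_j}}W_j\qquad\text{on }\cS_j,
\end{equation}
with an implicit constant independent of $B$. As $W_j>0$, we may enlarge $\cS_j$ to $\cI$ when taking expectations. The polynomials to which we now apply Lemma 2 have total degree $O(\log^2d)$, and satisfy $\|Q\|\le\exp(O(\log^3d))$. Their error terms therefore contribute $o(1)$ in all, even after multiplication by the factors in \eqref{pointwise}.

Since $V_J<2B$, Lemma 2 and \eqref{W} show that $\cS_J$ contributes $O(\mathcal M)$ to $\E[\one_{\cS}|L_f(e^{i\theta})|^{2k}]$.

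Next let $1\le j<J$. Let $m$ be the largest even integer not exceeding $\kappa V_{j+1}/2$, so that $m\ge\kappa V_j/8$. We have
$$\one_{\cS_j}\le\one_{\cI}\sum_{j<l\le J}\big(V_{j+1}^{-3/4}P_{j+1,l}\big)^m ,$$
and the sum has at most $V_j$ terms. By \eqref{budget}, Lemma 2 applies to the product of each term with $W_j$. In the model these two factors are independent. Taking $u=\sqrt m$ in \eqref{gauss} gives $\E^*P_{j+1,l}^m\le(O(m))^{m/2}$, so each term has model expectation at most $V_{j+1}^{-m/8}$ if $B$ is large. Apart from the error terms, $\cS_j$ therefore contributes
$$\ll\mathcal M\exp\Big(O(V_j)-\frac\kappa{64}V_j\log\frac{V_j}2\Big)\le\mathcal Me^{-V_j},$$
again for $B$ large. The sum over $j$ is $O(\mathcal M)$.

Lastly, apply \eqref{moment} to each $P_{1,l}$, with $m$ the largest even integer not exceeding $V_1^{3/4}$. This gives
\begin{equation}\label{first}
\Pr(\cS_0)\le d^{O(1)}\exp\big(-\tfrac12(\log d)^{3/2}\big).
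\end{equation}
By Cauchy--Schwarz and Lemma 4 with $2k$ in place of $k$, the contribution of $\cS_0$ is $o(1)$. Dividing by $\Pr(\cS)\gg1$ proves Theorem 1. \qed

\section{Proofs of the lemmas}

\subsection{Proof of Lemma 1}
Put $m=\lfloor d/2\rfloor$. Call a finite set $Z\subset Y(\Fb)$ a \emph{Cayley--Bacharach set} if no form of degree $m$ over $\Fb$ is non-zero at exactly one point of $Z$. Products of linear forms show that a non-empty Cayley--Bacharach set has at least $m+2$ points.

\vspace{6pt}
\emph{Step 1: a Cayley--Bacharach set $Z$ with $|Z|\le m^2/5$ lies in a section over $\Fb$ of degree at most $5|Z|/m$.} (For sharper statements of this kind in the plane, see Ellia and Peskine \cite{EP}.)

Dehomogenise by a linear form that vanishes nowhere on $Z$, and let $U_i$ be the space of functions on $Z$ given by forms of degree $i$. Then $1\in U_i$ and $U_iU_j=U_{i+j}$. The stabiliser of $U_m$ determines a partition of $Z$, and $U_m$ is the direct sum of its restrictions to the blocks. So each block is again a Cayley--Bacharach set, and on it the stabiliser of $U_m$ consists of the constants. We may multiply together the forms found for the separate blocks, so it is enough to treat a single block.

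For $i\le m$, the stabiliser of $U_i$ is contained in that of $U_m=U_iU_{m-i}$, and so also consists of the constants. Let $t=\lceil4|Z|/m\rceil$. Since $m<|Z|\le m^2/5$, we have $t\le5|Z|/m\le m$. Put $a=\lfloor m/t\rfloor\ge m/(2t)$. If no section of degree $t$ contained $Z$, then (a) would give $\dim U_t-1>t^2/2$. Repeated use of Proposition 2 would then give
$$|Z|\ge\dim U_{at}\ge a(\dim U_t-1)+1>\frac{mt}4\ge|Z|,$$
which is absurd. This proves Step 1. If $Z$ is Galois stable then its ideal is defined over $\F_q$, and the section can be taken over $\F_q$.

\vspace{6pt}
\emph{Step 2: suppose that $D\cap\Sigma=\emptyset$, that $\deg D=n\le m^2/5$, and that $\Gamma$ is empty or is a curve of degree at most $\epsilon d$. If}
$$\E[\one_{\Gamma\subset X_f}\,\eta_D\,\xi_D]\ne0,$$
\emph{then $D$ lies in a section of degree at most $\deg\Gamma+11n/d$.}

By (b), choose a form $G_0$ of degree $\deg\Gamma$ vanishing on $\Gamma$ but not on $Y$. Take $G_0=1$ if $\Gamma$ is empty. Let $Z$ be the set of geometric points of $D$ at which $G_0\ne0$. By Step 1, it is enough to show that $Z$ is a Cayley--Bacharach set.

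If it is not, some form $F$ of degree $m$ is non-zero at exactly one point $y\in Z$. Let $x\in D$ be the closed point below $y$. Multiply $G_0F$ by the square of a linear form through each geometric point of $\Sigma$, choosing these forms to be non-zero at $y$. The product has degree at most $\epsilon d+m+2\sqrt d\le d$, and we raise its degree to $d$ using a further linear form that is non-zero at $y$.

Let $H$ be the $\F_q$-space of forms of degree $d$ that vanish on $\Gamma$ and on $D\setminus\{x\}$, and have zero jets at $\Sigma$. We have built an element of $H\otimes\Fb$ that is non-zero at $y$ and zero at the other conjugates of $y$. Its Galois conjugates show that evaluation at $x$ maps $H$ onto the residue field of $x$. So $\xi_x$ has mean zero on each coset of $H$, while $\one_{\Gamma\subset X_f}\eta_D\xi_{D\setminus\{x\}}$ is constant on each coset. The expectation vanishes, contrary to hypothesis.

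\vspace{6pt}
\emph{Step 3: a sieve for $\cI$.} For an integer $0\le h\le\epsilon d$, put
$$\psi_h=\sum_{\deg\Gamma\le h}(-1)^{c(\Gamma)}\one_{\Gamma\subset X_f}.$$
The sum includes the empty curve, and $c(\Gamma)$ is the number of irreducible components over $\F_q$. By (b), $\psi_h\ll q^{Ch^2}$.

Suppose that the irreducible curves of degree at most $\epsilon d$ on which $f$ vanishes have total degree at most $h$. Then $\psi_h$ is a sum over all subsets of these curves, so $\psi_h=\one_{\cI}$. Otherwise, adding them one at a time, we find a curve in $X_f$ whose degree lies in $(h,2\epsilon d]$. By (b), (c) and our choice of $\epsilon$,
\begin{equation}\label{sieve}
\Pr(\psi_h\ne\one_{\cI})\le\sum_{h<j\le2\epsilon d}q^{Cj^2-jd/2}\ll q^{-(h+1)d/4}.
\end{equation}
In particular, taking $h=0$, the event $\cI$ fails with probability $O(q^{-d/4})$.

\vspace{6pt}
\emph{Step 4: summing over $D$.} Suppose first that $1\le n\le d/16$. Then $11n/d<1$, and a section of degree zero is empty. So Step 2, with $\Gamma$ empty, gives $\E[\eta_D\xi_D]=0$. The sum in the lemma is therefore $O(q^{2n-d/4})=O(q^{-d/8})$, which suffices.

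Now let $d/16<n\le\kappa d^2$, and put
$$h=\lceil16n/d\rceil\le32n/d,\qquad t=\lfloor43n/d\rfloor .$$
Note that $h\le t$. Choose $\kappa$ so small that, throughout this range,
$$n\le m^2/5,\qquad t\deg Y\le\epsilon d,\qquad Ct^2\le n/5 .$$
If $D$ lies in no section of degree $t$, then it lies in none of smaller degree, and Step 2 gives $\E[\psi_h\eta_D\xi_D]=0$. By \eqref{sieve}, these sets $D$ contribute
$$\ll q^{2n}\cdot q^{Ch^2}\cdot q^{-4n}\ll q^{-n}.$$

It remains to treat the $D$ that lie in a section $G$ of degree $t$. Fix $G$, and fix $f$ for which $\cI$ holds. Every component of $G$ has degree at most $\epsilon d$, so $X_f\cap G$ is finite. By B\'ezout's theorem it has degree at most $td\deg Y\ll n$, and so by \eqref{few} it consists of $\nu\ll n/\log n$ closed points. At every other point of $G$ we have $|\xi_x|=p_x$. Using (d),
$$\sum_{\substack{D\subset G\\ \deg D=n}}|\xi_D|\le\prod_{\substack{x\in G\\ \deg x\le n}}(1+|\xi_x|)\le2^\nu\exp\Big(\sum_{\substack{x\in G\\ \deg x\le n}}p_x\Big)\le2^\nu e^{O(t\log n)}=q^{o(n)}$$
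as $d\to\infty$. There are at most $q^{Ct^2}\le q^{n/5}$ choices of $G$. So these $D$ contribute $O(q^{n/4})$, and $n/4\le n/3-d/200$ because $n>d/16$. \qed

\subsection{Proof of Lemma 2}
We may omit any $P_i$ on which $Q$ does not depend, so every $R_i\le d^2$. Each $\xi_x$ takes just two values. Hence, regarding the $\xi_x$ as free variables with those values, there is a unique expansion
$$Q(P_1,\dots,P_J)=\sum_{D\cap\Sigma=\emptyset}c_D\,\xi_D,$$
in which each $c_D$ is a function of $(\xi_x)_{x\in\Sigma}$. The hypothesis on the degrees of $Q$ gives $c_D=0$ when $\deg D>\kappa d^2$.

To bound the other coefficients, apply
$$u^m=\frac{m!}{2\pi i}\oint_{|z|=1}e^{zu}\frac{dz}{z^{m+1}}$$
in each variable. This writes $Q(P_1,\dots,P_J)$ as an integral of functions $\prod_xe^{b_x\xi_x}$, with $|b_x|\le Kp_x^{1/2}$, against a complex measure of total variation at most $\|Q\|$. We have $e^{b_x\xi_x}=\alpha_x+\beta_x\xi_x$, where
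$$\alpha_x=\E^*e^{b_x\xi_x}=1+O_K(p_x^2),\qquad\beta_x=e^{-b_xp_x}(e^{b_x}-1)\ll_Kp_x^{1/2}.$$
Any product of distinct $\alpha_x$ with $\deg x\le d^2$ has modulus at most $d^{O_K(1)}$, and the points of $\Sigma$ give a factor of modulus at most $e^{K\sqrt d}$. By \eqref{few}, $e^{O_K(|D|)}\ll_Kq^{\deg D/12}$. Therefore
$$|c_D|\ll_K\|Q\|\,d^{O_K(1)}e^{K\sqrt d}\,q^{-5\deg D/12}.$$
Divided by this bound, $\eta c_D$ is a local weight. Since $5/12>1/3$, Lemma 1 shows that the non-empty $D$ contribute $O_K(\|Q\|q^{-d/300})$ to the left hand side of Lemma 2. In the model they contribute nothing. For the empty set, (f) and \eqref{sieve} give
$$\E[\one_{\cI}\eta c_\emptyset]=\E^*[\eta c_\emptyset]+O(q^{-d/4}\max|c_\emptyset|),$$
and the lemma follows. \qed

\subsection{Proof of Lemma 3}
Summing a geometric series gives $|a_x|\le4p_x^{1/2}$. On $\cS$, the trace formula reads
$$\#X_f(\F_{q^r})=q^r+1-A_r+q^{r/2}\tau_r .$$
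The left hand side equals $\sum_{\deg x\mid r}(\xi_x+p_x)\deg x$. By \eqref{points},
$$\tau_r=q^{-r/2}\sum_{\deg x\mid r}\xi_x\deg x+\one_{2\mid r}+O(q^{-r/6}).$$
Multiply by $v(r)\cos(r\theta)/r$ and sum over $r\le R$. The first term gives $P$, and the last gives $O(1)$. The middle term gives $\Lambda_R/2+O(1)$, because $v(r)=1+O(r/R)$ and
$$\sum_{r\le R}\frac{\cos2r\theta}r=\Lambda_R+O(1).$$

For bounded real $b$ we have $\log\E^*e^{b\xi_x}=\frac12b^2p_x+O(b^2p_x^2+|b|^3p_x)$. With $b=2ka_x$, the error terms have a bounded sum over $x$. If $\deg x=s$ then $a_x=v(s)\cos(s\theta)p_x^{1/2}+O(p_x)$. So \eqref{points} gives
$$\log\E^*e^{2kP}=2k^2\sum_{s\le R}\frac{\cos^2s\theta}s+O(1)=k^2\log R+k^2\Lambda_R+O(1),$$
as required. \qed

\subsection{Proof of Lemma 4}
We use \eqref{upper} and \eqref{moment}, neither of which relies on this lemma. Let $R$ run over the powers of two with $1\le R\le\kappa d^2/2$, and let $K\ge1$ be a constant. Apply \eqref{moment} to $KP^{(R)}$, with $m$ the largest even integer not exceeding $\kappa d^2/R$. This gives
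$$\Pr\big(\cI\text{ and }P^{(R)}>d^2/R\big)\ll_K d^{O_K(1)}\frac{m!}{(Kd^2/R)^m}\le d^{O_K(1)}K^{-\kappa d^2/(2R)}.$$
For $f\in\cF_d$, take the largest $R$ with $P^{(R)}\le d^2/R$. There is one, since $P^{(1)}=0$. By \eqref{upper},
$$|L_f(e^{i\theta})|^{2k}\le d^{2k}e^{O(d^2/R)}.$$
If $R$ is the last power of two in our range, this is $O(d^{2k})$. Otherwise $P^{(2R)}>d^2/(2R)$. When $K$ is large enough in terms of $k$ and $Y$, the factor $K^{-\kappa d^2/(4R)}$ in the probability of this event cancels $e^{O(d^2/R)}$. Summing over the $O(\log d)$ values of $R$ completes the proof. \qed

\section{Lower bounds and other moments}

\subsection{Proof of Theorem 2}
The number $k_0$ is the positive root of $k^2+k=1$, so the right hand side in Theorem 2 has the order of $\int_0^{2\pi}\mathcal M\,d\theta$. The upper bound thus follows from Theorem 1.

For the lower bound keep the parameters of \S3, and put $R=R_J\asymp d^2$. Let $P$ be as in Lemma 3, now with $v(r)=1-r/R$. The Fourier series of $\log|L_f(e^{i\theta})|$ is $\sum_r\tau_r\cos(r\theta)/r$, and inserting the weights $v(r)$ amounts to convolution with the Fej\'er kernel. That kernel is a probability density, so Jensen's inequality and Lemma 3 give
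$$\int_0^{2\pi}|L_f(e^{i\theta})|^{2k}d\theta\gg\int_0^{2\pi}e^{k\Lambda_R}e^{2kP}d\theta\qquad(f\in\cF_d).$$
It is therefore enough to prove, uniformly in $\theta$, that
\begin{equation}\label{lower}
\E[\one_{\cS}e^{2kP}]\gg\E^*e^{2kP}.
\end{equation}

Let $P_i$ be the part of $2kP$ with $R_{i-1}<\deg x\le R_i$, and let $W=\prod_{i\le J}T_{\ell_i}(P_i)$. As in \S3, $\E^*W\asymp\E^*e^{2kP}\ge1$, and $e^{2kP}\gg W$ whenever $|P_i|\le V_i^{3/4}$ for all $i$.

Let $\sigma_x$ be the indicator that the jet at $x$ is zero. For a constant $s_0$, put $\eta=\prod_{\deg x\le s_0}(1-\sigma_x)$. Let $\mathcal E$ be the event that $|P_1|>V_1^{3/4}$, or that $\sigma_x=1$ for some $x$ with $\deg x>\sqrt d$. Then $\one_{\cS}e^{2kP}$ is at least a positive constant times
\begin{equation}\label{minorant}
\one_{\cI}W\Big(\eta-\sum_{s_0<\deg x\le\sqrt d}\sigma_x-\sum_{2\le i\le J}V_i^{-3/2}P_i^2-\one_{\mathcal E}\Big).
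\end{equation}
Indeed the bracket is at most $1$, and it is positive only if $\cS$ holds and every $|P_i|\le V_i^{3/4}$.

By (g) and the argument for \eqref{first}, $\Pr(\cI\cap\mathcal E)$ is smaller than any fixed power of $1/d$. By Lemma 2 and \eqref{budget}, $\E[\one_{\cI}W^2]\le d^{O(1)}$. So by Cauchy--Schwarz the last term in \eqref{minorant} has expectation $o(1)$. Lemma 2 applies to each of the other $O(q^{2\sqrt d})$ terms, with total error $o(1)$. We may therefore compute them in the model.

All points of degree at most $\sqrt d$ belong to the first block. In the terms involving $\eta$ and $\sum\sigma_x$, we may replace $T_{\ell_1}(P_1)$ by $e^{P_1}$ at a cost of $o(\E^*W)$. This follows from \eqref{taylor} and Cauchy--Schwarz, since $\E^*(\sum\sigma_x)^2\ll1$. Under the probability measure with density proportional to $e^{P_1}$, the jets are still independent, and the probability of each value of a jet changes by a factor between $e^{-8k}$ and $e^{8k}$. So the new probability $\pi_x$ of $\sigma_x=1$ satisfies $\pi_x\ll p_x^3$ and $1-\pi_x\gg1$. Hence
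$$\prod_{\deg x\le s_0}(1-\pi_x)\ge c,\qquad\sum_{s_0<\deg x\le\sqrt d}\pi_x\ll q^{-s_0},$$
where $c>0$ and the implicit constant are independent of $s_0$ and $B$. For $i\ge2$, independence and \eqref{gauss} give $\E^*[P_i^2W]\ll\E^*W$. Altogether, \eqref{minorant} has expectation at least
$$\big(c-O(q^{-s_0})-O(B^{-3/2})-o(1)\big)\E^*W .$$
Taking $s_0$ and $B$ large proves \eqref{lower}. \qed

\subsection{Moments at several points}
The proof of Theorem 1 also bounds correlations between different points of the critical line.

\begin{thm}
Fix $k_1,\dots,k_a\ge0$. For real $\theta_1,\dots,\theta_a$, put $w(r)=2\sum_bk_b\cos r\theta_b$. For large $d$, uniformly in the $\theta_b$,
$$\frac1{|\cF_d|}\sum_{f\in\cF_d}\prod_{b=1}^a|L_f(e^{i\theta_b})|^{2k_b}\ll\exp\Big(\sum_{r\le g}\frac{w(r)^2}{2r}+\sum_{\substack{r\le g\\ r\text{ even}}}\frac{w(r)}r\Big).$$
\end{thm}

\begin{proof}
Apply Proposition 1 at each $\theta_b$, and replace $2k\cos r\theta$ by the bounded function $w(r)$ throughout \S3. The analogue of Lemma 4 follows from that lemma by H\"older's inequality. The calculation in \S4.3 shows that the left hand side of \eqref{W} becomes, up to constants, the stated bound with $R_j$ in place of $g$. Changing $R_j$ to $g$ costs a factor $V_j^{O(1)}$, which is absorbed by $e^{O(V_j)}$ in \eqref{pointwise}. The remaining steps are unchanged.
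\end{proof}

\subsection{Tate--Shafarevich groups}
Take $Y=\PP^2$, and fix an ordinary elliptic curve $E$ over $\F_q$. Its Frobenius eigenvalues are $q^{1/2}e^{\pm i\theta}$, with $\sin\theta\ne0$. Let $K_f$ be the function field of $X_f$. Milne \cite{Mi} proved that the Tate--Shafarevich group of $E$ over $K_f$ is finite, and when $E(K_f)$ is finite his formula gives its order as $q^g|L_f(e^{i\theta})|^2$. So Theorem 1 yields, for every fixed $k\ge0$,
$$\frac1{|\cF_d|}\sum_{\substack{f\in\cF_d\\ E(K_f)\text{ finite}}}\Big(\frac{\#\mathrm{Sha}(E/K_f)}{q^g}\Big)^k\ll g^{k^2}.$$

\section{Remarks on the limits of the method}
We have not proved a lower bound at a prescribed value of $\theta$. The proof of Theorem 2 shows that the bound in Theorem 1 is attained, up to a constant, after averaging against a Fej\'er kernel of width about $1/g$ centred at any given $\theta$. It does not rule out that $L_f$ vanishes at that particular point for most $f$. The usual way to exclude this is to compute a twisted first moment, which would require Lemma 1 for degrees up to about $g$. We have it only up to a small multiple of $g$. For the same reason we obtain no asymptotic formula.

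The restriction to curves enters in Step 4 of the proof of Lemma 1, where $X_f\cap G$ is a finite set. If $X_f$ were a surface, this intersection would be a curve. Its points over $\F_{q^r}$ would be as numerous as the fluctuations of size $q^r$ that one needs to measure, so taking absolute values would no longer suffice.

\begin{thebibliography}{99}
\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen, C. Westerland. Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions. arXiv:2302.07664.
\bibitem{BDFL} A. Bucur, C. David, B. Feigon, M. Lal\'in. Fluctuations in the number of points on smooth plane curves over finite fields. \emph{J. Number Theory} 130 (2010), 2528--2541.
\bibitem{BK} A. Bucur, K. S. Kedlaya. The probability that a complete intersection is smooth. \emph{J. Th\'eor. Nombres Bordeaux} 24 (2012), 541--556.
\bibitem{CM} A. Cafure, G. Matera. Improved explicit estimates on the number of solutions of equations over a finite field. \emph{Finite Fields Appl.} 12 (2006), 155--185.
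\bibitem{CFK} T. Claeys, J. Forkel, J. P. Keating. Moments of moments of the characteristic polynomials of random orthogonal and symplectic matrices. \emph{Proc. R. Soc. A} 479 (2023).
\bibitem{DFL} C. David, A. Florea, M. Lal\'in. Nonvanishing for cubic $L$-functions. \emph{Forum Math. Sigma} 9 (2021).
\bibitem{De} P. Deligne. La conjecture de Weil. I. \emph{Publ. Math. IH\'ES} 43 (1974), 273--307.
\bibitem{EP} Ph. Ellia, Ch. Peskine. Groupes de points de $\PP^2$: caract\`ere et position uniforme. In \emph{Algebraic Geometry (L'Aquila, 1988)}, Lecture Notes in Math. 1417, Springer, 1990, 111--116.
\bibitem{Fl} A. Florea. The fourth moment of quadratic Dirichlet $L$-functions over function fields. \emph{Geom. Funct. Anal.} 27 (2017), 541--595.
\bibitem{Ha} A. J. Harper. Sharp conditional bounds for moments of the Riemann zeta function. arXiv:1305.4618.
\bibitem{HLX} X.-D. Hou, K. H. Leung, Q. Xiang. A generalization of an addition theorem of Kneser. \emph{J. Number Theory} 97 (2002), 1--9.
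\bibitem{Ho} S. Howe. Random matrix statistics and zeroes of $L$-functions via probability in $\lambda$-rings. Preprint, 2024.
\bibitem{KaS} N. M. Katz, P. Sarnak. \emph{Random Matrices, Frobenius Eigenvalues, and Monodromy.} Amer. Math. Soc., 1999.
\bibitem{KeS} J. P. Keating, N. C. Snaith. Random matrix theory and $L$-functions at $s=1/2$. \emph{Comm. Math. Phys.} 214 (2000), 91--110.
\bibitem{MPPR} J. Miller, P. Patzt, D. Petersen, O. Randal-Williams. Uniform twisted homological stability. arXiv:2402.00354.
\bibitem{Mi} J. S. Milne. The Tate--\v Safarevi\v c group of a constant abelian variety. \emph{Invent. Math.} 6 (1968), 91--105.
\bibitem{MZ} D. Mirandola, G. Z\'emor. Critical pairs for the product Singleton bound. \emph{IEEE Trans. Inform. Theory} 61 (2015), 4928--4937.
\bibitem{Po} B. Poonen. Bertini theorems over finite fields. \emph{Ann. of Math.} 160 (2004), 1099--1127.
\bibitem{So} K. Soundararajan. Moments of the Riemann zeta function. \emph{Ann. of Math.} 170 (2009), 981--993.
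\end{thebibliography}

\end{document}
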